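\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[centering,vscale=0.75,hscale=0.8]{geometry}

\theoremstyle{plain}
\newtheorem{thmintro}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\GG}{\mathbb G}
\newcommand{\TT}{\mathbb T}
\newcommand{\BB}{\mathbb B}
\newcommand{\bH}{\mathbf H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
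\newcommand{\cX}{\mathcal X}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\sL}{\mathsf L}
\newcommand{\sP}{\mathsf P}
\newcommand{\ve}{\varepsilon}
\newcommand{\db}{\bar\partial}
\newcommand{\linf}{\ell_\infty}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\IH}{\mathrm{IH}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\rB}{\mathrm B}
\newcommand{\Heis}{\mathrm{Heis}}
\newcommand{\Vir}{\mathrm{Vir}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\cHom}{\mathcal Hom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Hecke operators for $G$-bundles on surfaces and $\cW$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct Hecke operators at the points of an arbitrary smooth complex projective surface $S$, for bundles under any simple, simply connected, simply laced group $G$. They act on the intersection cohomology of the Uhlenbeck stack of unobstructed $G$-bundles on $S$. We first define the algebra of all such operators, as a universal Ext-algebra of intersection complexes. We then prove a Satake isomorphism: this algebra is the completed algebra of modes of the principal $\cW$-algebra of $\mathrm{Lie}(G)$. We deduce a counterpart for $G$-bundles of the Grojnowski--Nakajima action, which extends the theorem of Braverman, Finkelberg and Nakajima from the affine plane to all projective surfaces. In particular the Virasoro algebra acts, with the central charge predicted by six-dimensional field theory.
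\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $S$ be a smooth complex projective surface, and let $G$ be a simple, simply connected, simply laced group with Lie algebra $\fg$, rank $r$ and Coxeter number $h$. Informally, a \emph{Hecke operator} at $x\in S$ changes a $G$-bundle at $x$ and leaves it untouched elsewhere. On a surface this cannot be taken literally, since a bundle is determined by its restriction to $S\smallsetminus x$. What can happen at $x$ is that a family of bundles loses part of its second Chern class there. Hecke operators should therefore relate the \emph{Uhlenbeck spaces}, which record this loss, for different values of $c_2$.

For vector bundles one can use torsion free sheaves instead, and correspondences between their moduli spaces. This gives the Heisenberg action of Grojnowski, Nakajima and Baranovsky \cite{Gr,Na,Bar}, and the larger algebras of \cite{Le,LQW,SV,MO,Ne,MMSV,Pf}. Outside type $A$ the Uhlenbeck spaces have no symplectic resolution, even locally \cite[\S 2]{NaL}, and no such correspondences are known. For the framed Uhlenbeck spaces $U_d$ of the \emph{affine plane}, Braverman, Finkelberg and Nakajima \cite{BFN} nevertheless constructed an action of the $\cW$-algebra of $\fg$ on equivariant intersection cohomology. Their operators are defined by localization to the fixed points of a torus, which does not exist on a general surface. Feigin and Gukov \cite{FG} predict that a vertex algebra acts on the cohomology of instanton moduli spaces for every four-manifold and every simply laced $G$.

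In this paper we construct Hecke operators at points for all $S$ and $G$ as above, and we determine the algebra they form. Call a $G$-bundle $E$ on $S$ \emph{unobstructed} if $H^2(S,\fg_E)=0$ and $c_2(E)\ge0$. We begin by constructing the spaces on which the operators act.

\begin{thmintro}[see Theorem \ref{thm:stack}]\label{intro:stack}
There is a normal analytic moduli stack $\cU_d(S)$ whose points are the pairs $(E,\sum m_ix_i)$ of an unobstructed bundle and an effective zero-cycle with $c_2(E)+\sum m_i=d$. Near such a point it is smoothly equivalent to $\prod U_{m_i}$, compatibly with the universal bundles near the $x_i$.
\end{thmintro}

Our main idea is to define a Hecke operator on all families at once. We consider all families of germs of ideal bundles at a marked point which look locally like $U_m\times Y$. On the base of such a family, let $\IC_a$ be the intersection complex of the locus where the marked point has multiplicity at least $a$. A \emph{Hecke operator} is a morphism $\IC_a\to\IC_b[k]$ which is given on every such family and is compatible with base change. These operators form an algebra $\bH$ over $R=H^*(\rB\GL_2)=\C[c_1,c_2]$. It is the analogue, for a point on a surface, of the Ext-algebra of the intersection complexes on the affine Grassmannian.

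Let $\cW$ be the integral form over $R$ of the principal $\cW$-algebra of $\fg$ (see \S\ref{ss:BFN}). It is freely generated by $r$ fields. Our central result is the following Satake isomorphism.

\begin{thmintro}[see Theorem \ref{thm:satake}]\label{intro:satake}
The algebra $\bH$ is the completed algebra of modes of $\cW$. The ordered monomials in the modes of the generating fields form a topological $R$-basis of $\bH$.
\end{thmintro}

Commutators in $\bH$ are divisible by $c_2$, and we put $\{w,w'\}=[w,w']/c_2$. Applying Theorem \ref{intro:satake} to the family over $\cU_d(S)\times S$, and studying the collision of two marked points, we obtain:

\begin{thmintro}[see Theorem \ref{thm:action}]\label{intro:action}
For $w\in\bH$ and $\gamma\in H^*(S)$ there are canonical operators $w(\gamma)$ on $\bigoplus_d\IH^*(\cU_d(S))$, bilinear in $w$ and $\gamma$, such that
\[
1(\gamma)=\int_S\gamma,\qquad (c_iw)(\gamma)=w(c_i(S)\gamma),\qquad (ww')(\gamma)=\sum w(\gamma_{(1)})\,w'(\gamma_{(2)}),
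\]
where $\Delta_*\gamma=\sum\gamma_{(1)}\otimes\gamma_{(2)}$, and whose supercommutators are
\[
[w(\gamma),w'(\gamma')]=\{w,w'\}(\gamma\gamma').
\]
\end{thmintro}

To our knowledge, no such action was known on a projective surface in types $D$ and $E$. The conformal vector of $\cW$ already gives the following.

\begin{thmintro}[see Corollary \ref{cor:vir}]\label{intro:vir}
For every $k$, the Virasoro algebra acts on $\bigoplus_d\IH^k(\cU_d(S))$ with central charge
\[
c=r\,\chi_{\mathrm{top}}(S)+h\dim(G)\,K_S^2,
\]
and $L_0-c/24$ acts on the $d$-th summand by $d-r\chi_{\mathrm{top}}(S)/24$. If $K_S^2>0$, or if $S$ is a K3 surface, this representation is a direct sum of irreducible Verma modules.
\end{thmintro}

This is the central charge that Alday, Benini and Tachikawa \cite{ABT} derived from the anomaly of the six-dimensional $(2,0)$ theory. For $G=\SL_2$ it is the value $13\chi+18\sigma$ of \cite{FG}.

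Our proof uses \cite{BFN} in an essential way, so let us say what is added to it.
\begin{enumerate}
\item The operators of \cite{BFN} act on equivariant cohomology groups. We show that they come from morphisms of complexes which depend only on the germ of the bundle at the marked point. This is what allows us to move them to other surfaces.
\item Morphisms in a derived category cannot be glued from local pieces. We get around this by degenerating to normal cones, where an Euler class makes the glueing unique (Section \ref{sec:hecke}).
\item We prove a converse: there are no other Hecke operators.
\end{enumerate}

\begin{rem}
Several ideas are borrowed. The proof of Theorem \ref{intro:stack} is a holomorphic version of the glueing constructions of Taubes and Donaldson \cite{DK}; a projective Uhlenbeck space of semistable $G$-bundles was constructed by Balaji \cite{Bal}. The induction of Section \ref{sec:hecke} is modelled on the Euler class argument of Atiyah and Bott \cite{AB} and on Rim\'anyi's method for Thom polynomials \cite{Ri}. The reduction to subtori of codimension one goes back to \cite{CS} and is also used in \cite{BFN}. The shape of the relations in Theorem \ref{intro:action} is the one found by Negu\c t \cite{Ne} for sheaves.
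\end{rem}

\medskip\noindent\textbf{Motivations and vistas.}
Hennion, Porta and Vezzosi \cite{HPV} proved formal glueing for $G$-bundles along flags as a first step towards a Geometric Langlands program for surfaces. They asked for a Hecke-like action attached to $G$-bundles on $S$, and hoped to relate it to the Grojnowski--Nakajima action. Theorems \ref{intro:satake} and \ref{intro:action} provide such an action for the points of $S$. We do not treat modifications along curves, obstructed bundles, or non simply laced groups; see Section \ref{sec:vistas}.

\medskip\noindent\textbf{Notations and conventions.}
Spaces and stacks are complex analytic, and not necessarily Hausdorff. Complexes of sheaves are constructible, with coefficients in $\C$, and on a stack they are defined by smooth descent. Intersection complexes are perverse, and $\IH^k(X)=H^k(X,\IC_X)$. We put $\GG=G\times\GL_2$ and $A=H^*(\rB\GG)$. We fix a maximal torus $T\subset G$, put $\TT=T\times(\C^\times)^2$ and $A_T=H^*(\rB\TT)=\C[\mathbf a,\ve_1,\ve_2]$, and let $F$ be the fraction field of $A_T$. Thus $c_1=\ve_1+\ve_2$ and $c_2=\ve_1\ve_2$. Roots have square length $2$, and $c_2(E)$ is the characteristic class of the polynomial $-(\mathbf a,\mathbf a)/2$. A map of germs is called \emph{equivariant} for a torus if it is so for the maximal compact subgroup.

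\section{Glueing for ideal bundles}\label{sec:glue}

This section proves Theorem \ref{intro:stack}. We cut a family of bundles on $S$ along a small spherical shell and paste its inner part into $\PP^2$. When the bundle is unobstructed, the operation can be reversed.

\subsection{Recollections on framed Uhlenbeck spaces}

Let $\Bun_d$ be the variety of $G$-bundles on $\PP^2$ with $c_2=d$, framed along the line $\linf$. We use the following results of \cite[\S\S4--7]{BFG}.
\begin{enumerate}[(U1)]
\item $\Bun_d$ is open in an irreducible affine $\GG$-variety of dimension $2hd$ with underlying set $\coprod_e\Bun_e\times\Sym^{d-e}\C^2$. Addition of cycles is a finite morphism. Dilations contract the variety to the \emph{vertex} $o=d\cdot0$. An embedding $G\subset\SL_N$ induces a finite injective map to the variety for $\SL_N$. The latter receives a morphism from the moduli space of framed torsion free sheaves, given by the double dual and the cycle of singularities.
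\item For $p\in\linf$ there is a morphism $\pi_p$ to $\Sym^d\C$ which records the lines through $p$ that are jumping lines or meet the cycle. Over sums of disjoint divisors the variety factorizes, by glueing modifications of the trivial bundle along disjoint lines.
\item The stalks of the intersection complex lie in even degrees, and the lowest one is one-dimensional.
\end{enumerate}
Let $U_d$ be the normalization of this variety. By (U3) the normalization map is a homeomorphism. Let $M_d$ and $M_d^\vee$ be the $\GG$-equivariant costalk and stalk of $\IC(U_d)$ at $o$; they are $\IH^*_{\GG,c}(U_d)$ and $\IH^*_\GG(U_d)$. By (U3) they are free over $A$. By the localization theorem the map $M_d\to M_d^\vee$ becomes bijective over $F$, so it is injective. We put $M=\bigoplus M_d\subset M^\vee=\bigoplus M_d^\vee$, and call $d$ the \emph{level}.

\begin{defin}
Let $\Sigma\to B$ be a smooth family of surfaces over a normal space. An \emph{ideal family} is a $G$-bundle $E$ on $\Sigma\smallsetminus Z$ whose associated vector bundles extend coherently to $\Sigma$. Here $Z$ is a closed analytic subset of codimension at least $3$ with discrete fibres over $B$, which we are free to enlarge.
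\end{defin}

Each fibre $E_b$ extends uniquely to a bundle on $\Sigma_b$. For $z\in\Sigma_b$, trivialize $E_b$ on a small ball around $z$. This trivializes the nearby fibres on the boundary sphere, up to homotopy. The \emph{multiplicity} $\mu(z)$ is the relative second Chern number, on the ball, of a general nearby fibre. It is well defined because $B$ is locally irreducible. When the fibres are compact, the \emph{charge} is the second Chern number of a general fibre.

\begin{lem}\label{lem:univ}
There is a framed ideal family $\cE$ on $U_d\times\PP^2$ whose fibres and multiplicities are those given by \textup{(U1)}. Every framed ideal family of charge $d$ on $B\times\PP^2$ is the pullback of $\cE$ along a unique map $B\to U_d$.
\end{lem}

\begin{proof}
For $p\in\linf$ let $O_p\subset U_d\times\PP^2$ be the set of pairs $(u,z)$ such that $z\ne p$ and the line $pz$ does not occur in $\pi_p(u)$. Over $\Bun_d$ the universal bundle is trivialized on $O_p$ by extending the framing at $p$ along lines. The boundary of $U_d$ has codimension $2h-2\ge2$, so for $p\neq p'$ the transition function extends to $O_p\cap O_{p'}$. The complement of $O_p\cup O_{p'}\cup(\Bun_d\times\PP^2)$ is finite over the boundary. This defines $\cE$.

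Let $E$ be a family over $B$. If $B$ is a disc, the reflexive extension of the associated $\SL_N$-bundle is a flat family of framed torsion free sheaves. By (U1) the classifying map extends to the whole disc, and sends $b$ to $(E_b,\sum\mu(z)z)$. Applied to discs in $U_d$, this identifies the fibres and multiplicities of $\cE$. For general $B$ it shows that the classifying map extends across the general points of every divisor, hence everywhere by normality. Finally $E$ and the pullback of $\cE$ are both trivialized along the lines through $p$ or $p'$ which miss $Z$ and do not occur in $\pi_p$ or $\pi_{p'}$. The transition functions agree over a dense subset of $B$, so the two families are isomorphic.
\end{proof}

\subsection{Deformations on a shell}\label{ss:shell}

Let $D\subset S$ be the disjoint union of a smooth curve $D_1$, possibly empty, and a finite set. Let $E$ be a bundle framed along $D$, and assume that $H^0$ and $H^2$ of $\fg_E\otimes I_D$ vanish. Choose points $x_i\notin D$ and coordinate balls $\BB_i(1)\subset\BB_i(2)$ around them, with closures disjoint from each other and from $D$. Trivialize $E$ near these closures, and put
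\[
\Omega=S\smallsetminus\bigcup\BB_i(1),\qquad \BB=\bigcup\overline{\BB_i(2)},\qquad \Theta=\Omega\cap\BB .
\]
Fix a Sobolev index $s\ge4$. For $W=S,\Omega,\BB,\Theta$, let $\cL^q(W)$ be the Hilbert space of $(0,q)$-forms $a$ on $W$ with values in $\fg_E(-D_1)$ such that $a$ and $\db a$ are of class $H^s$. For $q=0$ we also require vanishing at the isolated points of $D$. Each $\cL(W)$ is a dg Lie algebra.

\begin{lem}\label{lem:coh}
The groups $H^0\cL(\Omega)$, $H^2\cL(\Omega)$ and $H^2\cL(\Theta)$ vanish, the sequence
\[
0\to H^1(S,\fg_E\otimes I_D)\to H^1\cL(\Omega)\to H^1\cL(\Theta)\to0
\]
is exact, and $\db\colon\cL^0(\Omega)\to\cL^1(\Omega)$ has closed range.
\end{lem}

\begin{proof}
A partition of unity shows that $0\to\cL(S)\to\cL(\Omega)\oplus\cL(\BB)\to\cL(\Theta)\to0$ is exact. By ellipticity $\cL(S)$ computes $H^*(S,\fg_E\otimes I_D)$. On a ball, a closed form of class $H^s$ and positive degree has a primitive of class $H^s$ \cite{Ko}. Hence $H^{>0}\cL(\BB)=0$, and also $H^2\cL(\Theta)=0$, because top forms extend to $\BB$. By Hartogs' theorem $H^0\cL(\BB)=H^0\cL(\Theta)$. The long exact sequence now gives the first two assertions.

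Let $f$ be a function with bounded support on $\{|z|\ge1\}\subset\C^2$, and put $z^\perp=(-\bar z_2,\bar z_1)$. The line $z+\C z^\perp$ stays in $\{|z|\geq1\}$, and the Cauchy formula on it reads
\[
f(z)=-\frac1\pi\int_\C\zeta^{-1}\,\partial_{\bar\zeta}\big(f(z+\zeta z^\perp)\big)\,dA(\zeta).
\]
Only a bounded set of $\zeta$ contributes, and the maps $z\mapsto z+\zeta z^\perp$ are real linear similarities. So $\|f\|_{H^s}\le C\|\db f\|_{H^s}$. With a cutoff function and interior regularity we get $\|f\|_{H^s}\le C(\|\db f\|_{H^s}+\|f\|_{L^2})$ on $\Omega$, and the range is closed by Rellich's lemma.
\end{proof}

Let $\MC(W)\subset\cL^1(W)$ be the set of $a$ such that $\db+a$ is integrable. By the Koszul--Malgrange theorem with parameters, a holomorphic map $B\to\MC(W)$ defines a family of bundles on the interior of $W$. Conversely, a germ of a family defined near $W$ gives such a map, once its fibres are identified smoothly with the central one, holomorphically in the parameter.

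We denote by primes the same objects for $S'=\coprod_i\PP^2$, framed along the lines at infinity, with the trivial bundle and the standard balls. Thus $\Theta'=\Theta$, and $H^1\cL(\Omega')\to H^1\cL(\Theta)$ is bijective.

\begin{lem}\label{lem:slice}
There is a Hilbert submanifold $0\in\cM\subset\MC(\Omega)$ with the following properties.
\begin{enumerate}
\item Given a family of framed bundles near $\Omega$ over a germ $(B,b)$, every isomorphism of class $H^s$ from its fibre at $b$ to a point of $\cM$ extends uniquely to a map $B\to\cM$ together with an isomorphism of families over $\Omega$.
\item Every germ of a deformation of the trivial bundle near $\Theta$ is isomorphic over $\Theta$ to a pullback from $(\cM',0)$.
\item Near $0$ there is an isomorphism $\cM\simeq\cM'\times Q$, with $Q$ open in $H^1(S,\fg_E\otimes I_D)$, and an isomorphism over $\Theta$ between the families coming from $\cM$ and $\cM'$, equal to the identity at $0$.
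\end{enumerate}
\end{lem}

\begin{proof}
Since $H^2$ vanishes, $\MC(\Omega)$ and $\MC(\Theta)$ are manifolds near $0$, whose tangent spaces are the closed forms. Choose $\cM$ tangent to a complement of the closed subspace $\db\cL^0(\Omega)$. After shrinking $\cM$, the gauge action $\cL^0(\Omega)\times\cM\to\MC(\Omega)$ is a local isomorphism at every point $(0,a)$. This gives (1).

The gauge action $\cL^0(\Theta)\times\cM'\to\MC(\Theta)$ has surjective differential at the origin, so it has a holomorphic local section through the origin. This gives (2). Composing the section with the restriction $\cM\to\MC(\Theta)$ gives a map $\cM\to\cM'$ and an isomorphism of the families over $\Theta$. The differential of this map is $H^1\cL(\Omega)\to H^1\cL(\Theta)$, so (3) follows from Lemma \ref{lem:coh}.
\end{proof}

\subsection{The Uhlenbeck stack}

From now on $D$ is empty or a smooth curve. A bundle framed along $D$ is \emph{unobstructed} if $H^2(\fg_E(-D))=0$ and $c_2(E)\ge0$.

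\begin{thm}\label{thm:stack}
There is a normal stack $\cU_d=\cU_d(S,D)$, carrying a framed ideal family, such that:
\begin{enumerate}
\item Framed ideal families over $B$ of charge $d$ with unobstructed fibres correspond to the morphisms $B\to\cU_d$ for which the preimage of the locus of bundles is dense. The points of $\cU_d$ are the pairs $(E,\zeta)$, with $E$ unobstructed and $\zeta\in\Sym^{d-c_2(E)}(S\smallsetminus D)$, and their automorphisms are those of $E$.
\item Let $u=(E,\sum m_ix_i)$, with the $x_i$ distinct and $m_i\ge0$. There is a smooth map from a neighbourhood of the origin in $\prod U_{m_i}\times Q$ to $\cU_d$, with $Q$ a manifold, which sends the origin to $u$. On a ball around $x_i$ the pulled back family is isomorphic to the family $\cE$ of $U_{m_i}$. For varying $m_i$ these maps commute with adding points near the $x_i$.
\item If $H^0(\fg_E(-D))=0$, these maps are \'etale. They can then be chosen equivariant, together with the isomorphisms of families, for any compact group of symmetries of $(S,D,E)$ which fixes the $x_i$ and acts on the framing through $G$.
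\item The map $(u,x)\mapsto(u+ax,x)$ identifies $\cU_{d-a}\times(S\smallsetminus D)$ with the normalization of the locus $\{\mu(x)\ge a\}$ in $\cU_d\times(S\smallsetminus D)$, and is a homeomorphism onto this locus.
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: local families.} Given $u$, enlarge $D$ by finitely many auxiliary points so as to kill $H^0$. This does not change $H^2$, so \S\ref{ss:shell} applies. By Lemma \ref{lem:slice}(1) for $S'$, the families $\cE$ define a map $f$ to $\cM'$ from a neighbourhood $O$ of the vertex in $\prod U_{m_i}$. Put $X=O\times Q$. Over $X$ we glue the families $\cE$ on the balls to the family on $\Omega$ given by $f\times\id\colon X\to\cM$, using Lemma \ref{lem:slice}(3). The result is a framed ideal family on $S$ with central point $u$.

By Serre duality and Hartogs' theorem, the vanishing of $H^2$ for a fibre means that $\db$ is injective on the sections over $\Omega$ of its adjoint bundle twisted by $K_S(D_1)$. This is an open condition, by the estimate in Lemma \ref{lem:coh}. So we may assume that all fibres are unobstructed.

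\emph{Step 2: universality.} By Lemma \ref{lem:slice}(2), any germ of an ideal family can be pasted into $\PP^2$. By Lemma \ref{lem:univ} it is then a pullback from some $(U_m,o)$. In particular an ideal family extends across every point of multiplicity zero.

Take a framed ideal family over a germ $(B,b)$, and an isomorphism of its fibre at $b$ with the fibre at a point of $X$, matching the multiplicities. The family is a bundle near $\Omega$, so Lemma \ref{lem:slice}(1) gives a map $(f',q)\colon B\to\cM'\times Q$. Glue the family on the balls to the family on $\Omega'$ given by $f'$. Lemma \ref{lem:univ} yields a map $g\colon B\to O$, and $f'=f\circ g$ by uniqueness in Lemma \ref{lem:slice}(1). Hence the given isomorphism extends to an isomorphism with the pullback along $(g,q)$. Each step was forced, so the map and the isomorphism are unique. Thus $X$ is universal at each of its points.

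\emph{Step 3: the stack.} For a family over $B$, the trivializations at the auxiliary points form a torsor over an open subset of $B$. By Step 2, the germs of maps to $X$, together with isomorphisms of families, form a space which is \'etale over this torsor. Take for $B$ and $X$ the disjoint union of all the spaces of Step 1. We obtain a smooth groupoid, and its quotient $\cU_d$ satisfies (1). By uniqueness, $f$ does not change when points are added near the origins, so (2) holds.

In (3) no auxiliary points are needed. We choose the coordinates and trivializations equivariantly, and all the complements in Lemma \ref{lem:slice} orthogonal for invariant metrics. For (4), statement (2) shows that the normalization is a homeomorphism, and that the family restricted to it extends across $x$ to an ideal family of charge $d-a$. The resulting map to $\cU_{d-a}\times(S\smallsetminus D)$ is \'etale by (2), and bijective on points and automorphism groups by (1).
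\end{proof}

By Lemma \ref{lem:univ} we have $\cU_d(\PP^2,\linf)=U_d$, so the theorem also describes $U_d$ near each of its points. A \emph{product neighbourhood} of $u$ will mean an isomorphism of the germ at $u$ with the germ of $\prod U_{m_i}\times Q$ at the origin, together with isomorphisms of the families near the $x_i$.

\section{The Hecke algebra of a point}\label{sec:hecke}

In this section we define $\bH$ and compute its size. We construct operators by induction on the multiplicity of the marked point. At each step we must glue two morphisms in a derived category, and a degeneration makes this glueing canonical.

\subsection{Charts and Hecke operators}

A \emph{pointed family} over a normal stack $X$ is a smooth family of surfaces with a section $x$ and an ideal family, all taken as germs along $x$. It is given smooth-locally on $X$, with descent data. The \emph{standard} pointed family over $U_m\times Y$ is $(\C^2,0,\cE)$.

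\begin{defin}
A \emph{chart} is a stack $X$ with a pointed family, which has a smooth cover by open subsets of spaces $U_m\times Y$, with $Y$ normal, on which the family is standard. We require $\mu(x)$ to be bounded, and call its maximum the \emph{height} of $X$. A map from $X$ to a smooth stack $B$ is \emph{regular} if the cover can be chosen with $Y=Y_0\times B_0$, the map being induced by a smooth map $B_0\to B$.
\end{defin}

By Theorem \ref{thm:stack}, the cover can be refined so that a given point is the image of a point of $\{o\}\times Y$. The same theorem, followed by a translation of $\C^2$, shows that $\cU_d(S)\times S$ is a chart.

Let $X^{(a)}$ be the normalization of $\{\mu(x)\ge a\}$. It is locally $U_{m-a}\times Y$, and it is again a chart. We denote by $\IC_a$ its intersection complex, viewed on $X$. If $X\to B$ is regular and $B'\to B$ is any map from a normal stack, then $X'=X\times_BB'$ is a chart. Its complex $\IC_a$ is the tensor product of the pullbacks of $\IC_a$ and of $\IC(B')[-\dim B]$.

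\begin{defin}\label{def:hecke}
A \emph{Hecke operator} of type $(a,b)$ and degree $k$ assigns to every chart $X$ a morphism $w_X\colon\IC_a\to\IC_b[k]$, in such a way that:
\begin{enumerate}[(H1)]
\item $w$ is compatible with isomorphisms and with restriction to open substacks;
\item for $X'=X\times_BB'$ as above, $w_{X'}=w_X\boxtimes\id$.
\end{enumerate}
\end{defin}

Take $X=[U_{a+d}/\GG]$ and pass to stalks at $o$. We get $A$-linear maps $M^\vee_d\to M^\vee_{d+n}$, where $n=a-b$ is the \emph{shift} of $w$. So Hecke operators act on $M^\vee$.

\subsection{Degeneration to the normal cone}\label{ss:deg}

For an open subset $O\subset U_m\times Y$ put
\[
\widetilde O=\{(u,y,t)\in U_m\times Y\times\C : (t\cdot u,y)\in O\},
\]
with the standard pointed family. Over $t\ne0$, dilation by $t$ identifies it with $O\times\C^\times$ as a pointed family.

\begin{lem}\label{lem:rescale}
Let $O\subset U_m\times Y$ and $O'\subset U_m\times Y'$ be open. Let $\theta=(\theta_1,\theta_2)\colon O\to O'$ be an isomorphism of pointed families, covered by a change of coordinates $\phi$ and a bundle isomorphism $\psi$. Then $\theta\times\id$ extends to an isomorphism of pointed families $\widetilde O\to\widetilde O'$. At $t=0$ it is given by $(u,y)\mapsto(g(y)u,\theta_2(o,y))$, where $g(y)\in\GG$ is the value of $(\psi,d\phi)$ at the marked point over $(o,y)$.
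\end{lem}

\begin{proof}
The coordinate change $t^{-1}\phi(tz)$ extends to $t=0$. For $m=0$ so does $\psi$, so let $m>0$. Fix $u\in\Bun_m$ and $y$. The arc $t\mapsto\theta_1(t\cdot u,y)$ tends to $o$, and lies in $\Bun_m$ for small $t\ne0$. The ring of functions on $U_m$ is positively graded. So after a substitution $t=\tau^p$ this arc has the form $\tau^q\cdot u'(\tau)$, with $q>0$ and $u'(0)\ne o$. Put $\nu=\min(p,q)$, $u_1(\tau)=\tau^{p-\nu}\cdot u$ and $u_2(\tau)=\tau^{q-\nu}\cdot u'(\tau)$.

Blow up the ideal $(\tau^\nu,z_1,z_2)$ in the product of the disc and the surface. The result is normal, $\phi$ lifts to it, and it maps to $\PP^2$ by $[\tau^\nu:z_1:z_2]$. The fibre $\tau=0$ consists of the exceptional plane and the strict transform, which meet along $\linf$. The pullbacks of the families $\cE_{u_j(\tau)}$ extend our two families to the blow-up.

View $\psi$ as a meromorphic map between the associated vector bundles, and suppose that it has a pole of order $k>0$ along the exceptional plane. Then $\tau^k\psi$ is regular and vanishes on the strict transform. So it restricts on the plane to a nonzero map between framed bundles which vanishes on $\linf$. This is impossible, because such bundles are trivial on all lines close to $\linf$. The same applies to $\psi^{-1}$.

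Hence $\psi$ extends to an isomorphism of ideal families on the blow-up. On $\linf$ it is constant, equal to the value of $\psi$ at the marked point, as one sees on the strict transform. Comparing fibres and multiplicities gives $u_2(0)=g(y)u_1(0)$. One of these two points differs from $o$, so both do, and $p=q$. Therefore $t^{-1}\cdot\theta_1(t\cdot u,y)$ tends to $g(y)u$.

We have shown that $\theta$ and $\psi$ extend across the general points of the divisor $t=0$. By normality they extend everywhere, and so do their inverses.
\end{proof}

Let $X$ be a chart of height at most $m$, and let $Y\subset X$ be the closed substack $\{\mu(x)=m\}$. The construction $O\mapsto\widetilde O$ commutes with products with a manifold. So by Lemma \ref{lem:rescale} the spaces $\widetilde O$ glue with $X\times\C^\times$ to a chart $\widetilde X$ over $\C$, of height at most $m$. The group $\C^\times$ acts by $(u,y,t)\mapsto(\lambda\cdot u,y,\lambda^{-1}t)$, and we put
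\[
\cX=[\widetilde X/\C^\times].
\]
The map $\cX\to[\C/\C^\times]$ is regular. Its open fibre is $X$ and its closed fibre is
\begin{equation}\label{eq:N}
\cN=[U_m/\GG]\times_{\rB\GG}(Y\times\rB\C^\times).
\end{equation}
Here $Y\to\rB\GG$ classifies the fibre of the bundle and the tangent plane at $x$, and $\C^\times$ acts by dilations. A superscript $\circ$ will denote the open part $\mu(x)<m$.

\begin{prop}\label{prop:square}
Let $\mathbf I,\mathbf J$ be complexes on $\cX$ which on each $\widetilde O$ are pulled back from $U_m\times Y$, and which restrict on $\cN$ to $I\boxtimes I'$ and $J\boxtimes J'$. Here $I',J'$ are complexes on $Y$, and $I,J$ are complexes on $[U_m/\GG]$ such that $o^*I$ and $o^!J$ lie in even degrees. Then restriction gives a bijection
\[
\Ext^k_\cX(\mathbf I,\mathbf J)\longrightarrow\Ext^k_{\cX^\circ}(\mathbf I,\mathbf J)\times_{\Ext^k_{\cN^\circ}(\mathbf I,\mathbf J)}\Ext^k_\cN(\mathbf I,\mathbf J).
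\]
\end{prop}

\begin{proof}
We compare the long exact sequences of cohomology with supports of $\cHom(\mathbf I,\mathbf J)$ on $\cX$ and on $\cN$. The supports are $Y\times[\C/\C^\times]$ and $Y\times\rB\C^\times$. Everything is locally constant in $t$, so restriction is bijective on cohomology with supports. It suffices to show that on $\cN$ the cohomology with supports injects into the cohomology. Indeed, both sequences then break into short exact sequences with the same kernels.

Put $\cK=\cHom(I,J)$. The complex $o^!\cK=\cHom(o^*I,o^!J)$ on $\rB\GG$ is even, so it is a direct sum of shifted constant sheaves. The cohomology with supports is thus a sum of shifted copies of $\Ext^*_Y(I',J')[\hbar]$, where $\hbar$ generates $H^2(\rB\C^\times)$.

The cone of $o^!\cK\to o^*\cK$ has cohomology $H^*_\GG(U_m\smallsetminus o,\cK)$. Dilations have no fixed point in $U_m\smallsetminus o$. By the localization theorem this module is killed by a homogeneous $f\in A$ whose restriction to the dilations is nonzero. Complexes on $\rB\GG$ are perfect dg $A$-modules \cite{BL}, so after replacing $f$ by a power it kills the cone itself. Then multiplication by $f$ on $o^!\cK$ factors through $o^!\cK\to o^*\cK$. On $Y\times\rB\C^\times$, the class $f$ is a polynomial in $\hbar$ whose leading coefficient is a nonzero constant. So it acts injectively on $\Ext^*_Y(I',J')[\hbar]$. Hence the cohomology with supports injects even into the cohomology of the restriction to $Y\times\rB\C^\times$.
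\end{proof}

\subsection{The structure theorem}

\begin{thm}\label{thm:pbw}
Hecke operators of type $(a,b)$ act faithfully on $M^\vee$. The resulting space of operators depends only on $n=a-b$, and the direct sum $\bH$ of these spaces, over all shifts and degrees, is an $R$-algebra. Moreover:
\begin{enumerate}
\item If $w\in\bH$ has shift $n$ and vanishes in levels $<d$, then $w(M_d^\vee)\subset M_{d+n}$.
\item Every homogeneous $A$-linear map $M^\vee_d\to M_{d+n}$ arises from such a $w$.
\item If $w_d\in\bH$ vanishes in levels $<d$, and the $w_d$ have the same shift and degree, then $\sum_dw_d\in\bH$.
\end{enumerate}
\end{thm}

\begin{proof}
Fix $(a,b)$. Let $H_m$ be the graded space of operators defined on the charts of height at most $m$, with $H_{-1}=0$. Put $C=[U_m/\GG]$. We claim that evaluation gives a bijection
\begin{equation}\label{eq:ind}
H_m\longrightarrow H_{m-1}\times_{\Ext^*_{C^\circ}(\IC_a,\IC_b)}\Ext^*_C(\IC_a,\IC_b).
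\end{equation}

Take $(w,v)$ on the right, and a chart $X$ of height at most $m$. The morphism $w_{\cX^\circ}$ is defined. By (H2), applied first to $\cX^\circ\to[\C/\C^\times]$ and then to \eqref{eq:N}, it restricts on $\cN^\circ$ to $w_{C^\circ}\boxtimes\id$. So by Proposition \ref{prop:square} there is a unique morphism on $\cX$ which restricts to $w_{\cX^\circ}$ on $\cX^\circ$ and to $v\boxtimes\id$ on $\cN$. We define $w_X$ to be its restriction to $X$. Any preimage of $(w,v)$ must be given by this rule, so \eqref{eq:ind} is injective.

The formation of $\cX$ commutes with open restriction and with base change along regular maps, and the two conditions defining the morphism are preserved. By uniqueness, the rule satisfies (H1) and (H2). If $X$ has height less than $m$, then $\cX=X$ and we recover $w$. If $X=C$, then $\widetilde X=C\times\C$, the pullback of $v$ satisfies both conditions, and we recover $v$. This proves the claim.

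The cohomology of $\cHom(\IC_a,\IC_b)$ on $C$ with supports at $o$ is $\Hom_A(M^\vee_{m-a},M_{m-b})$. It injects into $\Ext^*_C$, since it injects into $\Hom_A(M^\vee_{m-a},M^\vee_{m-b})$. So $\Ext^*_C\to\Ext^*_{C^\circ}$ is onto, and \eqref{eq:ind} gives exact sequences
\[
0\to\Hom_A(M^\vee_{m-a},M_{m-b})\to H_m\to H_{m-1}\to0 .
\]
In each degree, the space of Hecke operators is the inverse limit of the $H_m$. This gives faithfulness and (1)--(3).

If $w$ has type $(a,b)$, then $X\mapsto w_{X^{(1)}}$ has type $(a+1,b+1)$ and acts on $M^\vee$ in the same way. By (1)--(3), every operator of type $(a+1,b+1)$ is obtained in this way. So any two operators can be given composable types, and $\bH$ is an algebra. It contains $R$, acting by the Chern classes of the tangent plane at $x$.
\end{proof}

We will need to compute Hecke operators at points other than the vertex.

\begin{cor}\label{cor:germ}
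Let $X$ be a chart which is a space, with an action of $\TT$ on $X$ and on the pointed family. Let $K\subset\TT$ be a subtorus fixing $u\in X$. Let $\theta$ be a $K$-equivariant isomorphism of pointed families from the germ $(X,u)$ to a germ $(U_m\times Y,(o,y))$, where $K$ acts on the standard family through a homomorphism $\kappa\colon K\to\TT$. Then $\theta$ identifies the action of $w\in\bH$ on the $K$-equivariant stalks at $u$ with $\kappa^*w\otimes\id$.
\end{cor}

\begin{proof}
We may assume that $X$ has height $m$. Evaluate $w$ on $[\widetilde X/\TT]$. Near the line $\{u\}\times\C$, the map $\theta$ identifies $\widetilde X$ with $U_m\times Y\times\C$, and the complexes are constant along this line. So $w$ acts on the stalks at $t=1$ as it does at $t=0$. There the assertion follows from (H2) and \eqref{eq:N}.
\end{proof}

\section{The Satake isomorphism}\label{sec:satake}

We now identify $\bH$. We characterize it, among all operators on $M^\vee$, by conditions attached to the subtori of codimension one in $\TT$. We then check these conditions for the $\cW$-algebra by reduction to $\SL_2$. When we localize $M$ or $M^\vee$ at a prime of $A_T$, we first extend scalars to $A_T$.

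\subsection{Recollections on $\cW$-algebras}\label{ss:BFN}

Let $\Heis$ be the Heisenberg vertex algebra over $R$ with modes $\sP^\lambda_n$, for $\lambda\in\mathrm{Lie}(T)^*$, and relations $[\sP^\lambda_m,\sP^\mu_n]=-m\delta_{m,-n}(\lambda,\mu)c_2$. For a simple root $\alpha$, let $\Vir_\alpha\subset\Heis$ be generated by the field with modes
\begin{equation}\label{eq:FF}
\sL^\alpha_n=-\tfrac14\sum_m:\!\sP^\alpha_m\sP^\alpha_{n-m}\!:-\tfrac{n+1}2\,c_1\sP^\alpha_n .
\end{equation}
We put $\cW=\bigcap_\alpha\Vir_\alpha\otimes\Heis(\alpha^\perp)$. By \cite[Appendix B]{BFN}, which refines a theorem of Feigin and Frenkel, $\cW\otimes_R\C[\ve_1,\ve_2]$ is the integral form of the principal $\cW$-algebra of $\fg$ at level $-h-\ve_2/\ve_1$. It is freely generated by $r$ fields. Averaging over $\ve_1\leftrightarrow\ve_2$, we may take them in $\cW$.

Let $L$ be $T$, or the Levi subgroup with one simple root $\alpha$, and let $T_L$ be its connected centre. The fixed locus of $T_L$ in $U_d$ is $\Sym^d\C^2$ in the first case. In the second case it is homeomorphic to the space $U_d$ for $\SL_2$. Let $\cI^L_d$ be the intersection complex of the closure of the locus of $L$-bundles; for $L=T$ it vanishes unless $d=0$. The \emph{hyperbolic restriction} is $\Phi_L=i^*j^!$, where $j$ is the inclusion of the attracting set of a dominant cocharacter of $T_L$ with centralizer $L$, and $i$ is the inclusion of the fixed locus in the attracting set. Put
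\[
N_L^\vee=\bigoplus_dH^*_\TT(\Phi_L\IC(U_d)).
\]
By the localization theorem, the natural map $N_L^\vee\to M^\vee\otimes A_T$ is bijective at the generic point of $\mathrm{Lie}(K)$, for every subtorus $K\supset T_L$. The following collects what we use from \cite[\S\S4, 6, 8]{BFN}; see also \cite{NaL}.

\begin{thm}[Braverman--Finkelberg--Nakajima]\label{thm:BFN}\leavevmode
\begin{enumerate}
\item $\Phi_L\IC(U_d)$ is a semisimple perverse sheaf. Let $V^L_k$ be the multiplicity space, in $\Phi_L\IC(U_k)$, of the constant sheaf $\C[2]$ on $\{k\cdot z\}\simeq\C^2$. Let $\bigoplus\cA^L_j$ be the symmetric algebra on the sheaves $V^L_k\otimes\C[2]$, for the addition of cycles. Then
\[
\Phi_L\IC(U_d)\simeq\bigoplus_e\mathrm{add}_*(\cI^L_e\boxtimes\cA^L_{d-e}),
\]
by the isomorphism given at general points of each stratum by factorization and the Thom isomorphism.
\item In particular $N_T^\vee=A_T[\eta]$, where the variables $\eta$ form a basis of $\bigoplus V^T_k$ and have degree $-2$. Put $\xi=c_2\eta$. Then $\Heis$ acts on $N^\vee_T$. For $k>0$ the $\sP_{-k}$ span the multiplications by the $\xi$ of level $k$, the $\sP_k$ span the derivatives $\partial=\partial/\partial\eta$ of level $k$, and $\sP^\lambda_0=(\lambda,\mathbf a-c_1\rho)$.
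\item For $L\ne T$, the module $N^\vee_L$ is the tensor product of the module $M^\vee$ of $\SL_2$ and $\Sym(\bigoplus V_k^L)$. Identify $N_L^\vee$ and $N_T^\vee$ with $M^\vee$ over $F$. Then $\Vir_\alpha$ acts on the first factor, as it does for the group $\SL_2$. The algebra $\Heis(\alpha^\perp)$ acts on the second factor, with coefficients polynomial in $\ve_1,\ve_2$ and the characters of $L$.
\item $\cW$ preserves $M$ and $M^\vee$, which are its universal Verma module and the dual one. That is, consider ordered monomials in the modes of the generating fields. Those in the negative modes, applied to $1\in M_0$, form an $A$-basis of $M$. Those in the positive modes, viewed as maps $M_d^\vee\to M_0^\vee$, form an $A$-basis of the dual of $M^\vee_d$. Those in the zero modes act on $M_0$ by an $R$-basis of $A$.
\end{enumerate}
\end{thm}

Here, as usual, symmetric powers are identified with symmetric tensors by summing over permutations. The equivariant costalks of $\Phi_T\IC(U_d)$ at $o$ form the submodule $A_T[\xi]\subset N^\vee_T$. So at the primes $(\ve_1)$ and $(\ve_2)$, whose subtori contain $T$, we have
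\begin{equation}\label{eq:eps}
M=A_T[\xi]\subset A_T[\eta]=M^\vee .
\end{equation}

\subsection{Product neighbourhoods and hyperbolic restriction}

Let $D\neq\emptyset$, and let $X\subset\cU_d(S,D)$ be a $T_L$-stable open substack which is a space. Near a fixed point $u$, the attracting set is the zero locus of the local functions with weights of one sign. So $\Phi_L\IC(X)$ is defined, and can be computed in any equivariant product neighbourhood. With the Thom isomorphism for $Q$, such a neighbourhood identifies the stalk of $\Phi_L\IC(X)$ at $u$ with a shift of $\bigotimes_i(\Phi_L\IC(U_{m_i}))_o$.

\begin{lem}\label{lem:canon}
This identification does not depend on the equivariant product neighbourhood.
\end{lem}

\begin{proof}
Two choices differ by an equivariant automorphism $\theta$ of the germ of $U_{m_1}\times Y$, where $Y=\prod_{i>1}U_{m_i}\times Q$. It is covered by isomorphisms of the pointed families at all the $x_i$. Its action on the stalk does not change under isotopies through equivariant automorphisms. Lemma \ref{lem:rescale} gives such an isotopy from $\theta$ to $(v,y)\mapsto(g(y)v,\theta_2(o,y))$. Contracting $Y$ by dilations, we make $g$ constant. It then lies in the centralizer $L\times\GL_2$ of $T_L$, which is connected, so we may take $g=1$. We repeat this for the other factors. There remains an equivariant holomorphic automorphism of $Q$, and it preserves the Thom class.
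\end{proof}

The factorization isomorphisms of (U2) are equivariant product neighbourhoods. A product neighbourhood of $u$, composed with product neighbourhoods in the $U_{m_i}$, gives one of each nearby point. A map between semisimple perverse sheaves is determined by its effect on the multiplicity spaces of the strata. So Lemma \ref{lem:canon} has two consequences:
\begin{enumerate}[(D1)]
\item The decomposition of Theorem \ref{thm:BFN}(1) for $L=T$ holds over the locus $\Sym^d(S\smallsetminus D)$ of points whose bundle is trivial, when this locus lies in $X$.
\item The equivariant product neighbourhoods of Theorem \ref{thm:stack}, which commute with adding points, respect the decompositions. On a summand $\mathrm{add}_*(\cI^L_e\boxtimes\cA^L_{d-e})$ they act through the first factor only.
\end{enumerate}

\subsection{Reduction to codimension one}

\begin{defin}
An operator on $N_T^\vee$ is a \emph{Fock operator} if it has the form $\sum_If_I(\xi)\partial^I$, with $f_I\in A_T[\xi]$. The sum runs over all multi-indices and may be infinite.
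\end{defin}

Fock operators form an algebra which contains the modes of $\Heis$. Since $\partial\xi=c_2$, the commutator of two of them is $c_2$ times a third.

\begin{prop}\label{prop:fock}
Every $w\in\bH$ is a Fock operator.
\end{prop}

\begin{proof}
Since $\Phi_T$ is a functor, $w$ preserves $N_T^\vee$. Like any linear operator on a polynomial ring, it can be written as $\sum f_I(\eta)\partial^I$.

Take $S=\PP^1\times\PP^1$ and $D=\PP^1\times\{\infty\}$. Let $X_d\subset\cU_d(S,D)$ be the open part where the bundle is trivial on a general line $\{z\}\times\PP^1$. These bundles have no framed automorphisms, so $X_d$ is a space with an action of $\TT$. We mark the point $x=(0,0)$. Let $\Gamma=\PP^1\times\{0\}$, with fixed points $x$ and $x'$. Then $w$ acts on
\[
\Lambda=\bigoplus_dH^*_\TT(\Sym^d\Gamma,\Phi_T\IC(X_d))=\Sym_{A_T}\Big(\bigoplus_kV^T_k\otimes H^*_\TT(\Gamma)\Big),
\]
where we used (D1). By (D2), restriction to the fixed cycles $mx+m'x'$ embeds $\Lambda$ into $A_T[\eta,\eta']$, and this embedding is induced by $H^*_\TT(\Gamma)\to A_T\oplus A_T$. The image of the last map has basis $(1,1)$, $(\ve_1,0)$. Hence
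\[
\Lambda=A_T[\eta+\eta',\ve_1\eta].
\]
By Corollary \ref{cor:germ}, $w$ acts on $A_T[\eta,\eta']$ through the variables $\eta$ only. Apply it to $(\eta+\eta')^I\in\Lambda$ and then put $\eta'=-\eta$. We find $I!\,f_I(\eta)\in A_T[\ve_1\eta]$. Exchanging the two axes gives $f_I\in A_T[\ve_2\eta]$. Hence $f_I\in A_T[\ve_1\ve_2\eta]$.
\end{proof}

\begin{lem}\label{lem:fixed}
Let $K\subset\TT$ be a subtorus of codimension one with $U_d^K\ne\{o\}$. Then either $K=\ker\ve_i$ for some $i$, or the following holds after conjugation by the Weyl group. The torus $K$ surjects onto $(\C^\times)^2$ and contains $T_L$ for some $L\neq T$, and $U_d^K\smallsetminus o$ is a finite disjoint union of one-dimensional $\TT$-orbits. Its points have the form $(E,m\cdot0)$, with $E$ a nontrivial $\SL_2$-bundle.
\end{lem}

\begin{proof}
If $T\subset K$, the fixed points are cycles in $\C^2$, and we are in the first case. Otherwise $K$ surjects onto $(\C^\times)^2$, so a fixed point is a pair $(E,m\cdot0)$. The bundle $E$ reduces to the centralizer of the identity component of $K\cap T$, which has semisimple rank at most one. As $E$ is nontrivial, this centralizer is conjugate to some $L\ne T$, and $E$ is an $\SL_2$-bundle.

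As an unframed bundle, $E$ is invariant under the torus of $\PP^2$. By \cite{Kl} it is described by three filtrations of $\C^2$, so it belongs to a countable set of isomorphism classes. The fixed points therefore lie in countably many orbits of $L\times(\C^\times)^2$. In each of these, they form finitely many orbits of the centralizer of $K$. This centralizer is $\TT$: otherwise $K\subset\ker\alpha$, so $K$ contains the dilations and fixes only $o$. Since the fixed locus is a variety, it consists of finitely many orbits.
\end{proof}

Fix $K$ and $E$ as in the second case. Put $e=c_2(E)>0$, and let $F_K$ be the fraction field of $H^*(\rB K)$. The action of $K$ on the fibre of $E$ and on the tangent plane at $0$ defines $\kappa\colon K\to\TT$. It is the inclusion on $T_L$, and it agrees with the inclusion after composing with $\ve_1$, $\ve_2$ or a character of $L$. Choose $K$-equivariant product neighbourhoods of the points $(E,m\cdot0)$ by Theorem \ref{thm:stack}. Restriction from $M_d^\vee=\IH^*_\GG(U_d)$ to the stalk at $(E,(d-e)\cdot0)$ then gives maps
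\[
\res_E\colon M^\vee_d\otimes A_T\longrightarrow M^\vee_{d-e}\otimes_{A,\kappa}F_K .
\]

\begin{prop}\label{prop:crit}
Let $w$ be an $A$-linear operator on $M^\vee$, of fixed shift $n$ and fixed degree. Then $w\in\bH$ if and only if
\begin{enumerate}[(a)]
\item $w$ is a Fock operator, and
\item $\res_E\circ w=\kappa^*w\circ\res_E$ for all $K$ and $E$ as above.
\end{enumerate}
\end{prop}

\begin{proof}
The conditions are necessary by Proposition \ref{prop:fock} and Corollary \ref{cor:germ}. For the converse, suppose that $w$ satisfies them and vanishes in levels $<d$. We show that $w(M_d^\vee)\subset M_{d+n}$. By Theorem \ref{thm:pbw}(2) we can then subtract an element of $\bH$ and increase $d$, and Theorem \ref{thm:pbw}(3) concludes.

Since $M_{d+n}$ is free, it is enough to check the inclusion at each prime $\fp\subset A_T$ of height one. By the localization theorem, $M_\fp=M^\vee_\fp$ unless $\fp$ defines the Lie algebra of a torus $K$ as in Lemma \ref{lem:fixed}.

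Let $\fp=(\ve_i)$, and write $w=\sum f_I(\xi)\partial^I$. By induction on the level of $I$, we have $f_I=0$ when this level is less than $d$. So $w(\eta^I)=I!f_I(\xi)$ for $I$ of level $d$, and we conclude by \eqref{eq:eps}.

In the remaining case we may conjugate $K$ by the Weyl group, since $w$ is defined over $A$. The quotient $(M^\vee_{d+n}/M_{d+n})_\fp$ embeds into $\IH^*_\TT(U_{d+n}\smallsetminus o)_\fp$. By localization and Lemma \ref{lem:fixed}, the latter embeds into the sum of the $K$-equivariant stalks at the fixed orbits. So $(M_{d+n})_\fp$ is the intersection of the kernels of the maps $\res_E$. By (b), $\res_E\circ w$ vanishes in level $d$, because $w$ vanishes in level $d-e$.
\end{proof}

\begin{cor}\label{cor:bracket}
If $w,w'\in\bH$, then $\{w,w'\}=[w,w']/c_2$ belongs to $\bH$.
\end{cor}

\begin{proof}
It is a Fock operator. So it preserves $M^\vee$ at the primes $(\ve_i)$ by \eqref{eq:eps}, and it clearly does at all other primes of height one. It satisfies (b) because $c_2\ne0$ in $F_K$.
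\end{proof}

\subsection{The case of $\SL_2$}

\begin{prop}\label{prop:sl2}
For $G=\SL_2$ and $n\ne0$, the operator $\sL_n=\sL^\alpha_n$ belongs to $\bH$.
\end{prop}

\begin{proof}
Here there is one variable $\xi_k$ in each level $k$. Both $\xi_k$ and $\partial_k$ have degree $2$, and $\sL_n$ has degree $4$. We view $\alpha$ as an element of $A_T$. The Weyl reflection acts semilinearly on $M^\vee\otimes F$, by $\alpha\mapsto-\alpha$. It commutes with $\bH$ and with all the $\sL_n$.

Let $n>0$. By Theorems \ref{thm:pbw}(2) and \ref{thm:BFN}(4) there is $\ell\in\bH$ of degree $4$ which agrees with $\sL_{-n}$ in level $0$. The difference $\ell-\sL_{-n}$ is a Fock operator. Each of its terms contains a derivative, and hence also a variable $\xi$. Comparing degrees gives
\[
\ell-\sL_{-n}=\sum_{k\ge1}b_k\,\xi_{k+n}\partial_k,\qquad b_k\in\C .
\]
Suppose that some $b_k$ is nonzero. Take the smallest such $k$, and put $N=k+n\ge2$. In level $k$ the image of our operator is the line $F\xi_N$, so this line is stable under the reflection. Hence the ratio of $\sL_1^N\xi_N$ to $\sL_N\xi_N$ is an even function of $\alpha$. By \eqref{eq:FF}, for $j\ne0$ the part of $\sL_j$ which is linear in the nonzero modes is $-\frac12(\alpha+jc_1)\sP^\alpha_j$. Moreover $\sL_1\sP^\alpha_{-j}\cdot1=jc_2\sP^\alpha_{1-j}\cdot1$ for $j\ge2$. So the ratio is a nonzero element of $\C(\ve_1,\ve_2)$ times
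\[
\frac{\alpha+c_1}{\alpha+Nc_1},
\]
which is not even. Thus $\sL_{-n}=\ell$.

Similarly, choose $\ell\in\bH$ of degree $4$ which agrees with $\sL_n$ in level $n$. Then $\ell-\sL_n=\sum_{k\ge1}b_k\xi_k\partial_{k+n}$. If it is nonzero, the kernel of $\partial_N$ in level $N$ is stable under the reflection for some $N\ge2$. So the ratio of $\partial_N(\sL_{-1}^N\cdot1)$ to $\partial_N(\sL_{-N}\cdot1)$ is even in $\alpha$. The same computation shows that it is proportional to $(\alpha-c_1)/(\alpha-Nc_1)$, which is again a contradiction.
\end{proof}

\subsection{Completion of the proof}

\begin{thm}\label{thm:satake}
All modes of $\cW$ belong to $\bH$. Every element of $\bH$ of fixed shift and degree is uniquely a possibly infinite $R$-linear combination of ordered monomials in the modes of the generating fields, with the negative modes on the left and the positive modes on the right.
\end{thm}

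\begin{proof}
Let $w$ be a mode of $\cW$. It acts on $M^\vee$ and is a Fock operator, so we only have to check condition (b) of Proposition \ref{prop:crit}. Fix $K\supset T_L$ and $E$.

The $T_L$-invariant part of the construction of Section \ref{sec:glue} is the same construction for $L$. So on the fixed loci, our product neighbourhoods of $(E,m\cdot0)$ induce product neighbourhoods for $\SL_2$. Restricting sections of $\Phi_L\IC$ to the stalks at these points gives a map
\[
\res^L_E\colon N^\vee_L\longrightarrow N^\vee_L\otimes_{A_T,\kappa}F_K .
\]
By (D2), it is the tensor product of the map $\res_E$ for $\SL_2$ and the identity of $\Sym(\bigoplus V^L_k)$.

By Propositions \ref{prop:sl2} and \ref{prop:crit} for $\SL_2$, the map $\res_E^L$ commutes with $\sL^\alpha_n$ for $n\ne0$. It also commutes with $\sL^\alpha_0=[\sL^\alpha_1,\sL^\alpha_{-1}]/2c_2$. It commutes with $\Heis(\alpha^\perp)$ by Theorem \ref{thm:BFN}(3), because $\kappa$ does not change $\ve_1$, $\ve_2$ or the characters of $L$. Since $\cW\subset\Vir_\alpha\otimes\Heis(\alpha^\perp)$, it commutes with $w$.

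Both $K$ and $\kappa(K)$ contain $T_L$. So the map $N_L^\vee\to M^\vee\otimes A_T$ identifies the sources of $\res^L_E$ and $\res_E$ over $F_K$, and also their targets. The two maps then differ by the Euler class of the normal bundle of the attracting set in $Q$. This is a nonzero element of $F_K$ which does not depend on the level. So (b) holds, and $w\in\bH$.

Consider an ordered monomial $w_-w_0w_+$ of shift $n$, where $w_+$ lowers the level by $d$. It vanishes in levels $<d$. By Theorem \ref{thm:BFN}(4), the restrictions of these monomials to level $d$ form an $R$-basis of $\Hom_A(M_d^\vee,M_{d+n})$. The last assertion follows from Theorem \ref{thm:pbw}, by induction on $d$.
\end{proof}

\section{Hecke operators on a projective surface}\label{sec:global}

Theorem \ref{thm:satake} already makes the modes of $\cW$ act on the cohomology of the charts $\cU_d(S)\times S$. But $c_2(S)$ is nilpotent, so this action says little about commutators. In this section we let two marked points collide, and thereby divide commutators by $c_2$ geometrically.

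\subsection{Two marked points}

A \emph{two-pointed chart} is defined like a chart, with two sections $x,x'$ and germs taken along their union. The local models are $U_m\times U_{m'}\times Y$, with two disjoint standard germs, and $U_m\times\C^2\times Y$, where $x=0$ and $x'$ is the point of $\C^2$. By Theorem \ref{thm:stack}, $\cU_d(S)\times S\times S$ is an example.

Let $\IC_{a,a'}$ be the intersection complex of the locus where the cycle contains $ax+a'x'$. In the second model this locus is homeomorphic to $U_{m-a-a'}\times\C^2\times Y$. Its normalization is a chart for each of the two sections. So operators $w,w'\in\bH$ of types $(a,b)$ and $(a',b')$ give morphisms $w(x)$ and $w'(x')$, which change the first and the second index. The locus $\Delta=\{x=x'\}$ is a chart, and we have restriction and Gysin maps
\[
\Delta^*\colon\IC_{a,a'}\to\IC^\Delta_{a+a'}[2],\qquad\Delta_*\colon\IC^\Delta_{b+b'}[2]\to\IC_{b,b'}[4].
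\]

\begin{prop}\label{prop:two}
On every two-pointed chart, $[w(x),w'(x')]=\Delta_*\circ\{w,w'\}\circ\Delta^*$.
\end{prop}

\begin{proof}
Let $\delta_X$ be the difference of the two sides. It satisfies the analogues of (H1) and (H2).

\emph{Step 1: $\Delta$ is empty.} We use induction on the maximum $m$ of $\mu(x)$. Form the degeneration $\cX$ at $x$, with the germ at $x'$ pulled back from $X$. By induction $\delta$ vanishes on $\cX^\circ$. On $\cN$, by (H2), $w(x)$ acts on the first factor of \eqref{eq:N} and $w'(x')$ on the second. So they commute. By Proposition \ref{prop:square} we get $\delta_\cX=0$, and hence $\delta_X=0$.

\emph{Step 2: the general case.} We use induction on the maximum $m$ of $\mu(x)$ on $\Delta$, starting from Step 1. Near the closed substack $Y=\{x=x',\ \mu(x)=m\}$, the local model is $C\times Y$ with $C=U_m\times\C^2$. We perform the construction of \S\ref{ss:deg} with the cone $C$ in place of $U_m$. Lemma \ref{lem:rescale} still applies, because the new coordinate transforms by $t^{-1}\phi(tz)$. Proposition \ref{prop:square} still applies as well, since its proof only uses that dilations contract the cone. So it suffices to show that $\delta$ vanishes on $\cX^\circ$ and on $\cN$. The first holds by induction. For the second, (H2) reduces us to $X=[C/\GG]$.

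On $[C/\GG]$, the class $\delta$ vanishes away from the vertex, by induction. So it comes from the cohomology with supports at the vertex. As in the proof of Theorem \ref{thm:pbw}, such a class is determined by its action on the equivariant stalks at the vertex. There $\Delta_*$ is multiplication by the Euler class $c_2$ of $\C^2$. So $\delta$ acts by $[w,w']-c_2\{w,w'\}=0$.
\end{proof}

\subsection{The action}

Let $w\in\bH$ have shift $n$. By Theorem \ref{thm:stack}(4), its value on the charts $\cU_m(S)\times S$ gives $H^*(S)$-linear maps
\[
w\colon H^*(S)\otimes\IH^*(\cU_d(S))\longrightarrow H^*(S)\otimes\IH^*(\cU_{d+n}(S)).
\]
For $\gamma\in H^*(S)$ we put $w(\gamma)v=\int_S\gamma\cdot w(1\otimes v)$.

\begin{thm}\label{thm:action}
The operators $w(\gamma)$ satisfy the relations of Theorem \ref{intro:action}.
\end{thm}

\begin{proof}
The maps above define an $H^*(S)$-linear action of the algebra $\bH$, in which $c_i$ acts by $c_i(S)$. This gives the first three relations. For the last one, apply Proposition \ref{prop:two} to $\cU_m(S)\times S\times S$, multiply by $\gamma\otimes\gamma'$, and integrate over $S\times S$.
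\end{proof}

\begin{cor}\label{cor:vir}
Theorem \ref{intro:vir} holds. In particular, if $K_S^2>0$ or $S$ is a K3 surface, there are canonical injections $\IH^k(\cU_d(S))\to\IH^k(\cU_{d+1}(S))$ for all $k$ and $d$.
\end{cor}

\begin{proof}
Let $(\lambda_i)$ be an orthonormal basis, and put
\[
\sL_n=-\tfrac12\sum_{i,m}:\!\sP^{\lambda_i}_m\sP^{\lambda_i}_{n-m}\!:-(n+1)c_1\sP^\rho_n .
\]
These are modes of $\cW$, because $\rho-\alpha/2$ is orthogonal to $\alpha$ for each simple root $\alpha$. The standard free field computation gives
\[
\{\sL_m,\sL_n\}=(m-n)\sL_{m+n}+\delta_{m,-n}\frac{m^3-m}{12}\big(rc_2+12(\rho,\rho)c_1^2\big),
\]
and $12(\rho,\rho)=h\dim G$. The operators $L_n=\sL_n(1)$ have degree zero. By Theorem \ref{thm:action} they satisfy the Virasoro relations with the stated central charge.

The operator $L_0$ comes from an endomorphism of degree zero of $\IC(\cU_d(S))$, so it can be computed on the locus of bundles. There the chart has height zero, and $\sL_0$ is the characteristic class by which it acts on $M_0$, namely $-\frac12(\mathbf a,\mathbf a)+\frac12(\rho,\rho)c_1^2$. Integrating over $S$ gives $L_0=d+h\dim(G)K_S^2/24$.

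If $K_S^2>0$, then $\chi_{\mathrm{top}}(S)>0$. So $c>1$ and all eigenvalues of $L_0$ are positive. The same holds for a K3 surface, where $\cU_0(S)$ is empty by Riemann--Roch and Serre duality. In this range all Verma modules are irreducible \cite{KR}. They therefore coincide with the dual Verma modules, and have no nontrivial extensions on which $L_0$ is semisimple. So the representation is a direct sum of Verma modules, and $L_{-1}$ is injective.
\end{proof}

\begin{rem}
The operators come from morphisms of complexes. So the results of this section also hold for any system of open substacks of the $\cU_d(S)$ defined by a condition on the bundle $E$ alone. Slope semistability is such a condition, as one sees by restricting to a general curve of large degree. If $K_S$ has negative degree, for instance on a del Pezzo surface, every semistable bundle is unobstructed. The algebra then acts on the intersection cohomology of the entire semistable Uhlenbeck stack.
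\end{rem}

\section{Vistas}\label{sec:vistas}

We end with three questions that this paper leaves open.

\medskip\noindent\textbf{Obstructed bundles.}
When $H^2(\fg_E)\neq0$, one expects the Uhlenbeck stack to be locally the zero locus of a map from $\prod U_{m_i}\times Q$ to $H^2(\fg_E)$. It should carry a virtual version of the intersection complex, on which $\bH$ acts.

\medskip\noindent\textbf{Other groups.}
Definition \ref{def:hecke} makes sense for every simple group. In view of \cite{BFG,BFN}, for non simply laced $G$ the algebra $\bH$ should be a twisted mode algebra attached to the Langlands dual of the affine Lie algebra of $\fg$.

\medskip\noindent\textbf{Curves and flags.}
The programs of \cite{GKV,HPV,FG} also involve modifications along curves $C\subset S$. By analogy with Proposition \ref{prop:two}, their commutators with $\bH$ should be supported on the flags $x\in C$. They would then be vertex operators for the algebra constructed here.

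\end{document}
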